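# A POLYNOMIAL SPECTRAL GAP FOR THE KONTSEVICH–ZORICH COCYCLE

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The group $G=\mathrm{SL}(2,\mathbb R)$ acts on each stratum of area one translation surfaces of genus $g$. An ergodic $G$–invariant probability measure has Lyapunov exponents
$$1=\lambda_1\ge\lambda_2\ge\dots\ge\lambda_g\ge 0,$$
which describe the growth of cohomology classes along the Teichmüller geodesic flow. The gap $1-\lambda_2$ governs how fast the straight line flow on a surface equidistributes ([Zor97], [Kon97], [For02]).

The gap is always positive. Veech proved this for a class of measures containing the Masur–Veech measures [Vee86], and Forni proved it in general [For02]. Athreya and Forni obtained a power saving for ergodic averages on every surface in almost every direction, with an exponent depending on the stratum [AF08]. Some dependence on the genus is necessary, since $\lambda_2$ tends to $1$ along the hyperelliptic components [EKMZ18].

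We ask how small the gap can be in genus $g$. To our knowledge, no explicit bound valid for all invariant measures has been given, and it was not known whether the gap could be smaller than every power of $g$. Forni's estimate improves on the trivial bound only by an amount that degenerates in the thin part of a stratum. Explicit constants controlling the thin part are far from polynomial; for example, those of Vorobets for counting cylinders are doubly exponential in $g$ [Vor03]. We show that the gap is nevertheless polynomial.

**Theorem 1.** *There is an absolute constant $c>0$ such that, for every $g\ge 2$ and every ergodic $G$–invariant probability measure on a stratum of genus $g$,*
$$\lambda_2\le 1-\kappa_g,\qquad\text{where}\qquad \kappa_g=\frac{c}{g^4(\log g)^6}.$$

There are Teichmüller curves with $1-\lambda_2$ of order $1/g$, so a power of $g$ is the correct form of the bound. We do not determine the best power, which lies between $1$ and $4$. Our argument also gives an effective form of the theorem of Athreya and Forni.

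**Theorem 2.** *Let $X$ be any area one translation surface of genus $g\ge2$ and let $f$ be a Lipschitz function on $X$. For almost every direction there is a constant $C$ such that every straight segment $\gamma$ of length $T\ge1$ in that direction, with no zero in its interior, satisfies*
$$\Big|\int_\gamma f\,ds-T\int_Xf\,dA\Big|\le C\,T^{1-\kappa_g}.$$

A $k$–gon whose angles are multiples of $\pi/N$ unfolds to a surface of genus at most $kN$. Hence, for a non-integrable billiard table of this kind, the saving is at least $c\,(kN)^{-4}(\log kN)^{-6}$.

The proof never uses a lower bound for the shortest saddle connection. We measure each part of the surface against its own size, as in the thick-thin decomposition of [Raf07], and show that the resulting total length is typically almost linear in $g$. We then follow a negative Sobolev norm of a fixed function along a Teichmüller disk. Such norms are a standard measure of mixing [MMP05]. This one turns out to be superharmonic, with a defect that the total length controls. The use of the Laplacian of a Teichmüller disk to study exponents goes back to [Kon97] and [For02]. Related second variation inequalities for energy and extremal length appear in [Tol12] and [Miy17].

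Section 2 contains the background. In Section 3 we define the *resistance* of a surface, estimate its typical value, and use it to bound functions near the zeros. In Section 4 we prove the differential inequality for the Sobolev norm (Theorem 11). Theorems 1 and 2 are deduced in Section 5, and Section 6 recalls examples with a small gap.

## 2. Translation surfaces

Let $X$ be a translation surface of area one and genus $g\ge2$, and let $\Sigma$ be its set of zeros. The cone angles add up to $2\pi n$, where
$$n=2g-2+|\Sigma|,\qquad 3\le n\le 4g-4.$$
We write $a_t=\operatorname{diag}(e^t,e^{-t})$, and $k_\theta$ for the rotation by $\theta$. For $h\in G$ we identify $hX$ with $X$ as a measure space. We give $\mathrm{SO}(2)\backslash G$ the hyperbolic metric in which $t\mapsto a_t$ has unit speed, and denote its Laplacian by $\Delta$.

**2.1. The Voronoi graph.** Let $d(x)$ be the distance from $x$ to $\Sigma$. The *$d$–length* of a path in $X\setminus\Sigma$ is $\int ds/d$. The points with at least two shortest segments to $\Sigma$ form a connected graph $V$ with at most $3n$ edges. Its complement consists of one star-shaped cell around each zero (see [MS91]). As a point moves radially outward in its cell, $d$ grows at unit speed until the point reaches $V$. In particular, $d$ attains its maximum on $V$. Polar coordinates in the cells give, for $F\ge0$,
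$$\int_XF(d)\,dA\le 2\pi n\int_0^\infty F(s)\,s\,ds.\tag{1}$$

Develop a saddle connection $e$ to a segment in the plane. For $0<\alpha<\pi$, the *left $\alpha$–cap* is the set of points to the left of the segment from which it is seen under an angle larger than $\alpha$. Call the cap *free* if the parametrization of $e$ extends to a map from the cap to $X\setminus\Sigma$ that is a translation in charts. Let $\alpha_e$ be the infimum of the $\alpha$ for which the left cap is free, and define $\beta_e$ in the same way on the right. Set
$$\ell(e)=\log\cot\frac{\alpha_e}2+\log\cot\frac{\beta_e}2 .$$

A disk having $e$ as a chord consists of $e$, a left $\alpha$–cap and a right $(\pi-\alpha)$–cap. The edges of $V$ are swept out by the centers of such disks for $\alpha_e<\alpha<\pi-\beta_e$. Thus they correspond to the saddle connections with $\ell(e)>0$. The disk has radius $|e|/(2\sin\alpha)$ and its center is at signed distance $\frac{|e|}2\cot\alpha$ from $e$. So the $d$–length of the edge is
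$$\int_{\alpha_e}^{\pi-\beta_e}\frac{d\alpha}{\sin\alpha}=\ell(e).$$
Let $L(X)$ be the total $d$–length of $V$.

Under $a_t$, the argument $\theta$ of a vector satisfies $\dot\theta=-\sin2\theta$. Hence the angle $\alpha$ between two vectors satisfies $|\dot\alpha|\le2\sin\alpha$, and $\log\cot(\alpha/2)$ changes at speed at most $2$. It follows that
$$|\ell(a_te)-\ell(e)|\le4|t|.\tag{2}$$

**2.2. Cylinders.** Cylinders are always maximal. The *modulus* $\operatorname{mod}(C)$ is the height of $C$ divided by its circumference. If two distinct cylinders meet, the circumference of each is at least the height of the other. So cylinders of modulus greater than $1$ are pairwise disjoint. Each of them occupies a total angle of at least $2\pi$ at the zeros, and therefore there are at most $n$ of them.

**2.3. Sobolev norms.** Functions are real valued unless we say otherwise, and $\|\cdot\|$ is the $L^2$ norm. Let $H^1$ be the space of functions $u\in L^2(X)$ with $\nabla u\in L^2$. The space $C_c^\infty(X\setminus\Sigma)$ is dense in $H^1$, so $\int du\wedge dv=0$ for $u,v\in H^1$. Let $\Lambda\ge0$ be the flat Laplacian with form domain $H^1$. It has discrete spectrum and its kernel consists of the constants. For $m>0$ and $f\in L^2$, put
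$$N_m(u)=\|\nabla u\|^2+m^2\|u\|^2,\qquad u_m=(\Lambda+m^2)^{-1}f,$$
$$E_m(f)=\langle f,u_m\rangle=N_m(u_m)=\sup_{0\ne\varphi\in H^1}\frac{\langle f,\varphi\rangle^2}{N_m(\varphi)}.$$
Fix $\sigma=1/(4\log n)$, and note that $\sigma\le 1/4$. For $f$ of mean zero, define
$$W(X,f)=\int_0^\infty E_m(f)\,m^{1-2\sigma}\,dm .$$
This is a multiple of $\langle\Lambda^{-\sigma}f,f\rangle$, so $W^{1/2}$ is a norm. We have $\|\nabla u_m\|^2=E_m+\frac m2\partial_mE_m$, and integration by parts gives
$$\int_0^\infty\|\nabla u_m\|^2\,m^{1-2\sigma}\,dm=\sigma W.\tag{3}$$
Applying $a_t$ changes $N_m$, $E_m$ and $W$ by a factor of at most $e^{2|t|}$.

**2.4. Recurrence.** Fix, once and for all, a compactly supported, absolutely continuous, $\mathrm{SO}(2)$–bi-invariant probability measure $\mu$ on $G$. Let $h_j=b_j\cdots b_1$, where the $b_i$ are independent with law $\mu$. There is a constant $\tau>0$ such that, almost surely, $h_j$ is at distance $o(j)$ from $a_{\tau j}k_\theta$ in $\mathrm{SO}(2)\backslash G$, for a random angle $\theta$ which is uniformly distributed (see [CE15, §4]). We use the following consequence of the work of Eskin, Mirzakhani and Mohammadi.

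**Theorem 3** ([CE15, Theorems 1.1 and 2.1]). *For every $X$ there is a $G$–invariant probability measure $\nu_X$ on its stratum with the following property. For every compactly supported continuous function $\phi$ on the stratum,*
$$\frac1T\int_0^T\phi(a_tk_\theta X)\,dt\to\int\phi\,d\nu_X\qquad\text{and}\qquad\frac1J\sum_{j=1}^J\phi(h_jX)\to\int\phi\,d\nu_X,$$
*for almost every $\theta$ and almost surely, respectively.*

**2.5. Notation.** We write $A\prec B$, or $B\succ A$, if $A\le CB$ for an absolute constant $C$. Such constants never depend on the genus. We write $x^+=\max(x,0)$ and $\log^+x=(\log x)^+$.

## 3. Resistance of a surface

Define the *resistance* of $X$ to be
$$M=M(X)=n+L(X)+\sum_C\big(\operatorname{mod}(C)-1\big)^+,$$
where the sum is over all cylinders.

The function $M$ is upper semicontinuous on the stratum. Indeed, $L$ is the sum of $\log\big(\cot\frac\alpha2\cot\frac\beta2\big)$ over the edges of any Delaunay triangulation, where $\alpha$ and $\beta$ are the angles opposite the edge. A limit of Delaunay triangulations is Delaunay, so $L$ is continuous. Also, cylinders of modulus greater than $1$ have circumference less than $1$, so along a convergent sequence of surfaces they subconverge to cylinders.

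**3.1. The typical resistance.** The next lemma is in the spirit of the nondivergence estimates of [MW02]. It is applied to quantities that are invariant under scaling, and it loses nothing with the genus.

**Lemma 4.** *Let $\nu$ be a $G$–invariant probability measure on a stratum. Let $e$ range either over saddle connections or over cylinders. Let $p(X,e)$ be a measurable, rotation invariant function, and let $b,N>0$. Suppose that*
$$p(a_tX,a_te)\ge p(X,e)-bt\qquad\text{for } t\ge0,$$
*and that on each surface $p>0$ for at most $N$ choices of $e$. Then, for $s\ge0$,*
$$\int\#\{e: p(X,e)>s\}\,d\nu\le2Ne^{-2s/b}.$$

*Proof.* Let $\tilde\nu$ be the measure on pairs $(X,e)$ obtained by integrating counting measure against $\nu$. It is $G$–invariant. Let $S_s=\{p>s\}$, so that $\tilde\nu(S_0)\le N$. By rotation invariance, the direction of $e$ is uniformly distributed on each $S_s$.

The pairs in $S_s$ whose slope has absolute value at most $1$ form a set of measure $\tilde\nu(S_s)/2$. For $t=s/b$, the map $a_t$ sends this set into the part of $S_0$ where the slope has absolute value at most $e^{-2t}$. Therefore
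$$\tfrac12\tilde\nu(S_s)\le\tfrac2\pi\arctan(e^{-2t})\,\tilde\nu(S_0)\le Ne^{-2t}.\qquad\square$$

**Theorem 5.** *There is an absolute constant $C_0$ such that the open set*
$$\mathcal G=\{X: M(X)<C_0\,n\log n\}$$
*has measure at least $1/2$ for every $G$–invariant probability measure $\nu$ on the stratum.*

*Proof.* By (2), Lemma 4 applies to $p=\ell$ with $b=4$ and $N=3n$. Integrating in $s$ gives $\int L\,d\nu\le12n$.

It also applies to $p=\log\operatorname{mod}$ with $b=2$ and $N=n$, because the modulus is the area divided by the square of the circumference. Thus, for $y\ge1$, the expected number of cylinders of modulus greater than $y$ is at most $2n/y$. So a cylinder of modulus greater than $16n$ exists with probability at most $1/8$, and
$$\int\sum_C\big(\min(\operatorname{mod}C,16n)-1\big)^+d\nu\le2n\log(16n).$$
Apply Markov's inequality to this sum and to $L$. $\square$

**3.2. Functions near the zeros.** Let $\iota(x)\le d(x)$ be the radius of the largest embedded Euclidean open disk in $X\setminus\Sigma$ centered at $x$. The function $\iota$ is $1$–Lipschitz, and $\iota\le1$. Define the *$\iota$–length* of a path to be $\int ds/\iota$. Let $B_x$ be the disk of radius $\iota(x)/2$ about $x$, and let $\bar u(x)$ be the average of a function $u$ over $B_x$.

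The following is a chaining argument of the kind used for Poincaré inequalities in the quasihyperbolic metric [SS90].

**Lemma 6.** *We have $d\le10M\iota$. If $x$ and $y$ are joined by a path of $d$–length $l$, then for every $u\in H^1$,*
$$|\bar u(x)-\bar u(y)|^2\prec(l+M)\,\|\nabla u\|^2.$$

*Proof.* Suppose that $\iota(z)<d(z)/10$, and choose $\iota'$ with $\iota(z)<\iota'<\min(2\iota(z),d(z)/10)$. The immersed disk of radius $d(z)$ about $z$ identifies two points of the concentric disk of radius $\iota'$. This identification is a translation, and it holds wherever both points lie in the larger disk. Hence $z$ lies in a cylinder $C$ of circumference $w<2\iota'$.

Each boundary component of $C$ contains a zero, so its distance from $z$ is at least $d(z)-w/2>4w$. Therefore $\operatorname{mod}(C)>8$ and
$$d(z)\le(\operatorname{mod}C+1)\,w\le4M\iota(z).$$
This proves the first claim.

For a cylinder $C$ of modulus greater than $8$ and circumference $w$, let $C'$ be the set of its points at distance at least $w$ from both boundary components. We have shown that $\iota\ge d/10$ outside the sets $C'$. On $C'$ we have $\iota\ge w/2$, so any two points of $C'$ are joined by a path of $\iota$–length at most $2(\operatorname{mod}C+1)$.

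Follow the given path. Whenever it enters some $C'$, take such a shortcut to its last point in $C'$. Each cylinder is used at most once, so the $\iota$–distance $\delta$ from $x$ to $y$ satisfies $\delta\prec l+M$.

Now take a path of $\iota$–length at most $\delta+1$. Divide it by points $x=x_0,\dots,x_J=y$ into arcs of $\iota$–length $1/10$, with the last one possibly shorter. The disk $B_i'$ of radius $\frac34\iota(x_i)$ about $x_i$ contains $B_{x_i}$ and $B_{x_{i+1}}$, and the three disks have comparable radii. The Euclidean Poincaré inequality gives
$$|\bar u(x_i)-\bar u(x_{i+1})|^2\prec\int_{B_i'}|\nabla u|^2 .$$
If $B'_i$ meets $B'_j$, the $\iota$–distance from $x_i$ to $x_j$ is at most $2\log4$. Since the path is almost minimizing, $|i-j|\prec1$. So the disks $B'_i$ have bounded overlap. The Cauchy–Schwarz inequality and the bound $J\prec\delta+1$ finish the proof. $\square$

We next show that a function of small energy cannot concentrate near $\Sigma$.

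**Theorem 7.** *If $u\in H^1$ has mean zero and $m,r>0$, then*
$$\int_{\{d\le r\}}u^2\,dA\prec n\,r^2\Big(M+\log^+\frac1{mr}\Big)N_m(u).$$

*Proof.* If $x$ is within distance $\iota(y)/3$ of $y$, then $y\in B_x$ and $B_x$ has radius at most $2\iota(y)/3$. By Fubini's theorem, the integral of a nonnegative function over $\{d\le r\}$ is at most $4$ times the integral over $x\in\{d\le2r\}$ of its average on $B_x$. Combining this with the Poincaré inequality on $B_x$, we get, for every $v\in H^1$,
$$\int_{\{d\le r\}}v^2\,dA\prec\int_{\{d\le2r\}}\big(\bar v(x)^2+\|\nabla v\|^2\big)\,dA(x).\tag{4}$$
In view of (1) and (4), it is enough to prove that
$$\bar u(x)^2\prec\Big(M+\log^+\frac1{m\,d(x)}\Big)N_m(u).\tag{5}$$
Let $y_0\in V$ be a point where $d$ takes its maximum value $d_0$.

Assume first that $d_0\ge M/m$. Move radially outward from $x$ until either $d\ge M/m$ or the graph $V$ is reached. In the second case, continue in $V$ to $y_0$. We arrive at a point $y$ with $d(y)\ge M/m$ along a path of $d$–length at most
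$$L+\log^+\frac{M}{m\,d(x)}.$$
By Lemma 6, $\iota(y)\ge1/(10m)$, and hence $\bar u(y)^2\prec m^2\|u\|^2$. The second part of Lemma 6 now gives (5).

Assume next that $d_0<M/m$. Every $x$ is joined to $y_0$ by a path of $d$–length at most $L+\log(d_0/d(x))$. So
$$|\bar u(x)-\bar u(y_0)|^2\prec\Big(M+\log\frac{d_0}{d(x)}\Big)\|\nabla u\|^2.\tag{6}$$
Lemma 6 gives $d_0\le10M$, and (1) gives $\int\log^+(1/d)\,dA\prec n$. Hence $\int\log(d_0/d)\,dA\prec M$. Apply (4) with $r=d_0$ to $v=u-\bar u(y_0)$. Since $u$ has mean zero,
$$\bar u(y_0)^2\le\|u-\bar u(y_0)\|^2\prec M\|\nabla u\|^2 .$$
Together with (6) and $d_0<M/m$, this gives (5). $\square$

## 4. The Sobolev norm along a Teichmüller disk

Fix $f\in L^2(X)$ of mean zero. We regard $E_m(f)$ and $W$, computed on $hX$, as functions of $h\in\mathrm{SO}(2)\backslash G$. All derivatives in this section are taken at the identity. Since $X$ is arbitrary, this is no restriction.

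**4.1. The second variation.** The function $E_m$ is superharmonic, and its Laplacian bounds $\Lambda u_m$ away from the zeros.

**Lemma 8.** *We have $\Delta E_m=-8D_m$, where $D_m\ge0$. For every $\varphi\in C_c^\infty(X\setminus\Sigma)$,*
$$\langle\nabla u_m,\nabla\varphi\rangle^2\prec D_m\big(\|\nabla\varphi\|^2+m^{-2}\|\nabla^2\varphi\|^2\big).$$
*Moreover, $W$ is a $C^2$ function and $\Delta W=-8\int_0^\infty D_m\,m^{1-2\sigma}dm$.*

*Proof.* Write $u=u_m$ and
$$J_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad J_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
The paths $s\mapsto\exp(sJ_i)$ are orthogonal unit speed geodesics. On $\exp(sJ_i)X$, the form $N_m$ becomes
$$v\mapsto\cosh(2s)\,\|\nabla v\|^2-\sinh(2s)\,\langle J_i\nabla v,\nabla v\rangle+m^2\|v\|^2 .$$
Let $v_i\in H^1$ be the solution of
$$\langle\nabla v_i,\nabla\psi\rangle+m^2\langle v_i,\psi\rangle=\langle J_i\nabla u,\nabla\psi\rangle\qquad\text{for all }\psi\in H^1.$$
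Expanding the inverse of the form in a Neumann series gives
$$E_m(s)=E_m+2s\,\langle J_i\nabla u,\nabla u\rangle+s^2\big(4N_m(v_i)-2\|\nabla u\|^2\big)+O(s^3).$$
Therefore $\Delta E_m=-8D_m$, with
$$D_m=\|\nabla u\|^2-N_m(v_1)-N_m(v_2).$$
The perturbation of $N_m$ is analytic in $h$ and is bounded relative to $N_m$, uniformly in $m$. So the derivatives of $E_m$ of any fixed order are $O(E_m)$, uniformly in $m$. We may therefore differentiate $W$ under the integral sign.

Put $v=v_1+iv_2$, $P=\partial_x+i\partial_y$ and $\bar P=\partial_x-i\partial_y$. We have $\|Pu\|=\|\nabla u\|$. Since $\int dv_1\wedge dv_2=0$, we also have $\|\bar Pv\|=\|\nabla v\|$. Finally,
$$\operatorname{Re}\langle Pu,\bar Pv\rangle=\langle J_1\nabla u,\nabla v_1\rangle+\langle J_2\nabla u,\nabla v_2\rangle=N_m(v_1)+N_m(v_2).$$
These three identities give
$$D_m=\|Pu-\bar Pv\|^2+m^2\|v\|^2\ge0.$$
For $\varphi\in C_c^\infty(X\setminus\Sigma)$, integration by parts yields
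$$\langle\nabla u,\nabla\varphi\rangle=\operatorname{Re}\langle Pu,P\varphi\rangle=\operatorname{Re}\langle Pu-\bar Pv,P\varphi\rangle-\operatorname{Re}\langle v,P^2\varphi\rangle .$$
The required estimate follows from the Cauchy–Schwarz inequality. $\square$

**4.2. Test functions.** We need one way of approximating $u_m$ by functions supported away from $\Sigma$, and one way of using a bound on $W$.

**Lemma 9.** *Let $u\in H^1$ and $r>0$, and put $S=\|\nabla u\|^2+r^{-2}\int_{\{d\le5r\}}u^2\,dA$. There is $\varphi\in C_c^\infty(X\setminus\Sigma)$ with*
$$r^{-2}\|u-\varphi\|^2+\|\nabla\varphi\|^2+r^2\|\nabla^2\varphi\|^2\prec S.$$

*Proof.* For a vector $z$ with $|z|<r$, translation by $z$ is defined on $\{d>r\}$. It is injective and preserves area. Let $\eta_r$ be a standard mollifier supported in $\{|z|<r\}$, and define
$$u^r(x)=\int u(x+z)\,\eta_r(z)\,dz\qquad\text{for }d(x)>r.$$
Minkowski's inequality gives the usual estimates in $L^2(\{d>r\})$:
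$$\|u-u^r\|\le r\|\nabla u\|,\qquad\|\nabla u^r\|\le\|\nabla u\|,\qquad\|\nabla^2u^r\|\prec r^{-1}\|\nabla u\|.$$
It also gives
$$\int_{\{2r\le d\le4r\}}(u^r)^2\le\int_{\{d\le5r\}}u^2 .$$
Let $\chi$ be the same mollification of the indicator function of $\{d>3r\}$, extended by zero. Then $\chi=0$ on $\{d\le2r\}$, $\chi=1$ on $\{d\ge4r\}$, and $|\nabla^j\chi|\prec r^{-j}$ for $j\le2$. By the product rule, $\varphi=\chi u^r$ has the stated properties. $\square$

**Lemma 10.** *Let $Q$ be a convex Euclidean polygon of perimeter $p$ whose interior is embedded in $X\setminus\Sigma$. Then*
$$\Big|\int_Qf\,dA\Big|^2\prec p\,W(X,f).$$

*Proof.* For $j\ge0$, let $\psi_j=\min(1,2^j\operatorname{dist}(\cdot,\partial Q))$ on $Q$, and $\psi_j=0$ elsewhere. Put $\psi_{-1}=0$. The $2^{-j}$–neighborhood of $\partial Q$ in $Q$ has area at most $2^{-j}p$, and $\operatorname{area}(Q)\le\min(1,p^2)\le p$. So $\psi_j\to1_Q$ in $L^2$ and
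$$N_{2^j}(\psi_j-\psi_{j-1})\prec2^jp .$$
Since $E_m$ decreases with $m$, we have $E_m\le2m^{2\sigma-2}W$. Hence
$$|\langle f,\psi_j-\psi_{j-1}\rangle|^2\prec2^{j(2\sigma-1)}\,p\,W.$$
Take square roots and sum over $j$, using $\sigma\le1/4$. $\square$

**4.3. The differential inequality.**

**Theorem 11.** *For every $X$ we have $\Delta W\le0$. There is an absolute constant $c_0>0$ such that, if $X\in\mathcal G$, then*
$$\Delta W\le-\frac{c_0}{n^4(\log n)^6}\,W .$$

*Proof.* The first claim is contained in Lemma 8. Suppose that $X\in\mathcal G$ and $f\ne0$. Let $b\in(0,1)$ be a small absolute constant, to be chosen below, and set
$$K=n^2\log n,\qquad\epsilon=b\,\sigma K^{-1/2},\qquad B=1+\log(1/b).$$
Until $b$ is chosen, implied constants do not depend on it.

Given $m$, let $r=\epsilon/m$, and apply Lemma 9 to $u=u_m$. The function $u$ has mean zero. Also, $M\prec n\log n$ and $\log(1/\epsilon)\prec B\log n$. So Theorem 7 gives
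$$S\prec BK\,E_m(f).\tag{7}$$
With $\varphi$ as in Lemma 9, write
$$\|\nabla u\|^2=\langle\nabla u,\nabla\varphi\rangle+\langle\Lambda u,u-\varphi\rangle .$$
By Lemmas 8 and 9,
$$|\langle\nabla u,\nabla\varphi\rangle|\prec\epsilon^{-1}(D_mS)^{1/2}.$$
For the second term, $N_{1/r}(u-\varphi)\prec S$ by Lemma 9. Also, $\Lambda u=\Lambda(\Lambda+m^2)^{-1}f$, so the spectral theorem gives $E_{1/r}(\Lambda u)\le E_{1/r}(f)$. Hence
$$|\langle\Lambda u,u-\varphi\rangle|\prec\big(E_{m/\epsilon}(f)\,S\big)^{1/2}.$$
Combining these estimates with (7), we obtain
$$\|\nabla u_m\|^2\prec(BKE_m)^{1/2}\big(\epsilon^{-1}D_m^{1/2}+E_{m/\epsilon}^{1/2}\big).$$

Integrate this against $m^{1-2\sigma}dm$. Put $D=\int_0^\infty D_m\,m^{1-2\sigma}dm$, and note that
$$\int_0^\infty E_{m/\epsilon}\,m^{1-2\sigma}dm=\epsilon^{2-2\sigma}W.$$
By (3) and the Cauchy–Schwarz inequality,
$$\sigma W\prec(BKW)^{1/2}\epsilon^{-1}D^{1/2}+(BK)^{1/2}\epsilon^{1-\sigma}W.\tag{8}$$
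The number $K^{1/2}/\sigma$ is at most an absolute power of $n$, and $\sigma=1/(4\log n)$. Therefore $\epsilon^{-\sigma}\prec b^{-1/4}$, and
$$(BK)^{1/2}\epsilon^{1-\sigma}W\prec B^{1/2}\,b^{3/4}\,\sigma W.$$
Fix $b$ so small that this term can be absorbed into the left side of (8). We are left with
$$D\succ\frac{\sigma^2\epsilon^2}{K}\,W\succ\frac{\sigma^4}{K^2}\,W\succ\frac{W}{n^4(\log n)^6}.$$
Since $\Delta W=-8D$, the theorem follows. $\square$

## 5. Proof of the main theorem

We first turn Theorem 11 into decay along almost every Teichmüller ray. This fixes the constant $c$ in the definition of $\kappa_g$, which we also take small enough that $\kappa_g<1/4$.

**Theorem 12.** *For every $X$, every nonzero $f\in L^2(X)$ of mean zero, and almost every $\theta$,*
$$\limsup_{t\to\infty}\frac1t\log W(a_tk_\theta X,f)\le-4\kappa_g .$$

*Proof.* The function $F(h)=\log W(hX,f)$ is $C^2$ and $2$–Lipschitz on $\mathrm{SO}(2)\backslash G$. By Theorem 5, there is a compactly supported continuous function $\phi$ on the stratum with
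$$0\le\phi\le1_{\mathcal G}\qquad\text{and}\qquad\int\phi\,d\nu_X\ge1/3.$$
Put $\kappa'=c_0\,n^{-4}(\log n)^{-6}$. Since $\Delta\log W\le\Delta W/W$, Theorem 11 gives
$$\Delta F(h)\le-\kappa'\phi(hX).$$

By Green's formula, there is a nonzero, compactly supported, integrable function $\Phi\ge0$ on $G$, depending only on $\mu$, such that
$$\int F(bh)\,d\mu(b)-F(h)=\int\Phi(b)\,(\Delta F)(bh)\,db .$$
The right side is at most $-\kappa'\psi(hX)$, where $\psi(Y)=\int\Phi(b)\,\phi(bY)\,db$. The function $\psi$ is continuous and compactly supported, and $\int\psi\,d\nu_X\ge\frac13\int\Phi$.

Thus the random variables
$$F(h_{j+1})-F(h_j)+\kappa'\psi(h_jX)$$
are uniformly bounded and have nonpositive conditional expectation given the past. The law of large numbers for martingales and Theorem 3 imply that, almost surely,
$$\limsup_{j\to\infty}\frac{F(h_j)}j\le-\frac{\kappa'}3\int\Phi .$$
The walk tracks a uniformly distributed ray sublinearly (Section 2.4), and $F$ is Lipschitz. Hence, for almost every $\theta$,
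$$\limsup_{t\to\infty}\frac{F(a_tk_\theta)}t\le-\frac{\kappa'}{3\tau}\int\Phi .$$
The numbers $\tau$ and $\int\Phi$ are absolute constants, and $n\le4g-4$. This proves the theorem. $\square$

*Proof of Theorem 1.* The exponent $\lambda_2$ is the top exponent of the invariant subbundle
$$H^1_0(X)=\{\xi\in H^1(X;\mathbb R):\ \xi\wedge[dx]=\xi\wedge[dy]=0\},$$
equipped with the Hodge norm (see [For02]). If a smooth closed form $\alpha=p\,dx+q\,dy$ represents a class $\xi\in H^1_0(X)$, then $p$ and $q$ are in $L^2$ and have mean zero.

On any surface $Y$ of the stratum, choose a triangulation by saddle connections. Choose closed forms $\beta_1,\dots,\beta_{2g}$ that have constant coefficients on each triangle and represent a basis of $H^1(Y;\mathbb R)$. The numbers $\int\alpha\wedge\beta_j$ determine $\xi$. They are linear combinations of the integrals of $p$ and $q$ over the triangles. By Lemma 10,
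$$\|\xi\|_Y\le C(Y)\big(W(Y,p)^{1/2}+W(Y,q)^{1/2}\big).\tag{9}$$
The same triangulation can be used on nearby surfaces, so $C(Y)$ may be taken bounded on compact sets.

Let $\nu$ be the given measure. By rotation invariance and Fubini's theorem, there is a surface $X$ such that, for almost every $\theta$, the point $k_\theta X$ is Oseledets regular and its forward orbit returns to a compact set at arbitrarily large times. Choose forms $\alpha_i=p_i\,dx+q_i\,dy$ representing a basis $\xi_i$ of $H^1_0(X)$. Choose such a $\theta$ for which Theorem 12 also holds for all the nonzero functions among the $p_i$ and $q_i$.

In the flat coordinates of $X_t=a_tk_\theta X$, the coefficients of $\alpha_i$ are linear combinations of $p_i$ and $q_i$ with weights of size at most $e^t$. So (9) gives
$$\|\xi_i\|_{X_t}\le e^{(1-2\kappa_g+o(1))t}$$
along the return times. Every $\xi_i$ therefore has exponent at most $1-2\kappa_g$. Since the $\xi_i$ span $H^1_0(X)$, we conclude that $\lambda_2\le1-2\kappa_g$. $\square$

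*Proof of Theorem 2.* We may assume that $f$ is nonzero and has mean zero. The direction in question is the vertical direction of $k_\theta X$. Put $X_t=a_tk_\theta X$. For almost every $\theta$, Theorem 12 holds for $f$. By Theorem 3, for almost every $\theta$ there is also a compact set $\mathcal K$ with the following property: for each large $T$ there is $t\le\log T$ such that $X_t\in\mathcal K$ and $t=(1-o(1))\log T$. In the rest of this proof, constants may depend on $X$, $f$ and $\theta$.

Choose $s>0$ so that all saddle connections on surfaces in $\mathcal K$ are longer than $10s$. On such a surface, let $I$ be a vertical segment of length at most $s$ with no zero in its interior. Then $I$ is a side of an embedded rectangle $Q$ of width $s$. Indeed, if zeros obstructed the rectangles on both sides of $I$, there would be a saddle connection of length at most $3s$. If an unobstructed rectangle overlapped itself, there would be a cylinder of circumference at most $2s$, and hence a saddle connection of at most that length.

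On $X_t$, the segment $\gamma$ has length $Te^{-t}\ge1$. Divide it into $O(Te^{-t})$ such segments $I$. On $k_\theta X$, the corresponding rectangle $Q$ has width $se^{-t}$ and height at most $se^t$. As $f$ is Lipschitz,
$$\int_If\,ds=\frac{e^t}s\int_Qf\,dA+O(1),$$
where the integral on the left is taken on $k_\theta X$. Lemma 10, applied on $X_t$, and Theorem 12 give
$$\Big|\int_Qf\,dA\Big|\le e^{(-2\kappa_g+o(1))t}.$$
Summing over the segments, we get $\big|\int_\gamma f\,ds\big|\le T^{1-2\kappa_g+o(1)}$, uniformly in $\gamma$. This proves the theorem for large $T$. For bounded $T$ it is immediate. $\square$

## 6. An example

We recall a family of surfaces whose gap tends to zero polynomially. Let $N\ge4$ be even, and consider the cyclic cover
$$w^N=(z-z_1)(z-z_2)(z-z_3)^{N-1}(z-z_4)^{N-1}$$
of the pillowcase with corners $z_1,\dots,z_4$. It has genus $g=N-1$. The flat structure of the pillowcase lifts to a translation structure, whose $G$–orbit is closed and carries an ergodic invariant probability measure. By [EKZ11], the nonnegative exponents of this measure are
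$$2\min\Big(\frac kN,\,1-\frac kN\Big),\qquad k=1,\dots,N-1.$$
In particular, $1-\lambda_2=2/(g+1)$. Similarly, the double regular $(2g+1)$–gon has $1-\lambda_2=2/(2g-1)$ in every genus $g\ge2$ [BM10].

Let $\gamma_g$ be the infimum of $1-\lambda_2$ over all ergodic $G$–invariant probability measures in genus $g$. These examples and Theorem 1 give
$$\frac{c}{g^4(\log g)^6}\le\gamma_g\le\frac2{2g-1}.$$
Thus $\log(1/\gamma_g)$ is comparable to $\log g$.
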